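# Krull dimension of enveloping algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the Krull dimension of the enveloping algebra of every finite-dimensional Lie algebra in characteristic zero, and of all its quotients in the reductive case. For an algebraic Lie algebra, we determine the prime quotients whose Krull dimension is half their Gelfand–Kirillov dimension.

## 1. Introduction

Throughout, $\mathbb K$ is an algebraically closed field of characteristic $0$, $\mathfrak g$ is a finite-dimensional Lie algebra over $\mathbb K$, and $U(\mathfrak g)$ is its enveloping algebra. For a finitely generated left module $M$, we write $d(M)$ for its Gelfand–Kirillov dimension. We write $\kappa(M)$ for its Krull dimension in the sense of Rentschler and Gabriel [19], that is, the deviation of its lattice of submodules. For a prime quotient $A$ of $U(\mathfrak g)$, we write $c(A)$ for the transcendence degree of its centre.

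**Definition 1.1.** A quotient of $U(\mathfrak g)$ has *finite length* if its two-sided ideals satisfy the descending chain condition.

Simple quotients have finite length. So do primitive quotients when $\mathfrak g$ is reductive.

The problem of computing $\kappa(U(\mathfrak g))$ goes back to [19]. One always has $\kappa(U(\mathfrak g))\le\dim\mathfrak g$, with equality for solvable $\mathfrak g$. Smith [20] found the value $2$ for $\mathfrak{sl}_2$. Using work of Bezrukavnikov, Braverman and Positselskii [4], Levasseur [15] proved that for semisimple $\mathfrak g$ the value is the dimension of a Borel subalgebra. Ardakov and Grojnowski [1] gave a second proof. Levasseur's method allows a Weyl algebra as a tensor factor, which is enough for some special mixed Lie algebras, but to our knowledge the general case has remained open. *We prove that, for every $\mathfrak g$, $\kappa(U(\mathfrak g))$ is the dimension of a maximal solvable subalgebra* (Theorem 5.1.1).

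Most of the paper concerns the harder question of quotients. The model is the Weyl algebra, for which $\kappa=d/2$. Quotients have been studied for solvable algebras (see [10] and [16, ch. 14]) and for minimal primitive ideals of semisimple algebras (see [14]). *For reductive $\mathfrak g$, we prove that every prime quotient satisfies $\kappa(A)=\frac12(d(A)+c(A))$* (Theorem 3.2.1). This gives the Krull dimension of every quotient. *For algebraic $\mathfrak g$, we prove that every prime quotient satisfies $\kappa(A)\ge\frac12(d(A)+c(A))$, and that $\kappa(A)=\frac12d(A)$ if and only if $A$ has finite length* (Theorem 4.1.1). We do not obtain the exact value for all the other prime quotients of a non-reductive algebra.

The passage from reductive to algebraic Lie algebras follows the method by which Duflo, Khalgui and Torasso [9] classify coadjoint orbits of reductive type, which comes from Duflo's Mackey theory [8]. One restricts a linear form to a unipotent ideal, replaces $\mathfrak g$ by a quotient of the stabilizer, and repeats until only a reductive algebra acting on a Heisenberg algebra is left. Here we carry a quotient of $U(\mathfrak g)$ through this reduction. Either it lies over a single orbit at every step, and is locally a tensor product of a ring of differential operators and a quotient for the final reductive algebra, or it meets a smaller orbit at some step. In the second case, that orbit forces $\kappa>d/2$.

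Two other ideas are borrowed. The upper bound of 3.1 is the localization argument of [1], combined with Steinberg's dimension formula. The lower bound of 2.2 uses Gabber's maximality principle much as his proof of catenarity for solvable algebras does (see [13, ch. 9]), but for left ideals stable under a solvable subalgebra.

## 2. Solvable subalgebras and lower bounds

Modules are finitely generated left modules unless we say otherwise. The zero module has both dimensions equal to $-\infty$. A nonzero module is *pure* if $d$ takes the same value on all its nonzero submodules. We write $\mathcal W_n$ for the $n$-th Weyl algebra. The letter $\Omega$ denotes a smooth irreducible affine variety, and $D(\Omega)$ its ring of differential operators.

### 2.1. Generalities.

The following facts are standard; see [16, ch. 6 and 8] and [13].

1. The value of $\kappa$ or $d$ on an extension is the maximum of its values on the two terms. On nonzero $U(\mathfrak g)$-modules, $d$ takes integer values.
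2. For a quotient $A$ of $U(\mathfrak g)$, both $\kappa(A)$ and $d(A)$ are the maxima of their values on the $A/P$, for $P$ a minimal prime.
3. If $x$ is an injective endomorphism of $M$, then $\kappa(M/xM)\le\kappa(M)-1$ and $d(M/xM)\le d(M)-1$.
4. If the lattice of submodules of $M$ has a strictly increasing map to the product of those of $M_1,\dots,M_k$, then $\kappa(M)\le\max\kappa(M_i)$.
5. A prime quotient of $U(\mathfrak g)$ is pure. In a semiprime quotient, an ideal contained in no minimal prime contains a regular element.

We also need Gabber's maximality principle ([5, Theorem 1.14]; see also [13, ch. 9]).

*Let $E$ be a $U(\mathfrak g)$-module, not necessarily finitely generated, whose nonzero finitely generated submodules all have Gelfand–Kirillov dimension $n$. Let $N$ be one of them. Among the finitely generated submodules $N'\supset N$ with $d(N'/N)\le n-2$, there is a largest one.*

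### 2.2. Solvable algebras of endomorphisms.

**Lemma 2.2.1.** *Let $N$ be a pure $U(\mathfrak g)$-module. Let $\mathfrak s$ be a finite-dimensional solvable Lie algebra acting on $N$ by module endomorphisms, with $\mathfrak sN\ne N$. Then $N$ has a nonzero subquotient $N'$, formed from $\mathfrak s$-stable submodules, such that $\mathfrak sN'=0$ and*
$$d(N)-\kappa(N)\le d(N')-\kappa(N').$$

*Proof.* We use induction on $\dim\mathfrak s$. By Lie's theorem, a nonzero $\mathfrak s$ has a one-dimensional ideal $\mathbb Kx$. The kernels and images of the powers of $x$ are $\mathfrak s$-stable. It suffices to find a pure subquotient $N'$ which is killed by $x$, has $\mathfrak sN'\neq N'$, and satisfies the inequality.

Put $n=d(N)$, and choose $k$ with $\ker x^k=\ker x^{k+1}$. Each factor of the filtration
$$0\subset\ker x\subset\dots\subset\ker x^k\subset N$$
embeds in $N$ by a power of $x$, so it is zero or pure of dimension $n$. Coinvariants are right exact, so some factor $N_1$ satisfies $\mathfrak sN_1\ne N_1$. We have $\kappa(N_1)\le\kappa(N)$, and $x$ is either zero or injective on $N_1$. In the first case we are done.

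Suppose $x$ is injective. Apply the maximality principle to $N_1\subset N_1[x^{-1}]$, and let $\widetilde N$ be the resulting module. Choose $m$ with $x^m\widetilde N\subset N_1$. Let $T/x^{m+1}N_1$ be the largest submodule of $N_1/x^{m+1}N_1$ of dimension at most $n-2$. Then $T$ is $\mathfrak s$-stable and $x^{-m-1}T\subset\widetilde N$. Hence $T\subset xN_1\subset\mathfrak sN_1$.

Thus $N_2=N_1/T$ satisfies $\mathfrak sN_2\ne N_2$. By 2.1(3) and the choice of $T$, it is pure of dimension $n-1$, and $\kappa(N_2)\le\kappa(N)-1$. Since $x$ is nilpotent on $N_2$, the first part of the argument, applied to $N_2$, gives the required subquotient. ∎

### 2.3. Holonomic pairs.

In this subsection $\mathfrak g$ is the Lie algebra of an affine algebraic group. The unipotent radical of an algebraic subalgebra $\mathfrak s$ is written ${}^u\mathfrak s$.

**Definitions 2.3.1.** A *pair* $(\mathfrak s,\chi)$ consists of a solvable algebraic subalgebra $\mathfrak s$ and a character $\chi$ of $\mathfrak s$.

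(i) Its *highest weight modules* are the nonzero quotients of the modules $U(\mathfrak g)\otimes_{U(\mathfrak s)}\mathbb K_{\chi'}$, where $\chi'$ is a character agreeing with $\chi$ on ${}^u\mathfrak s$.

(ii) The pair is *holonomic* if all these modules $M$ satisfy $2d(M)\le d(U(\mathfrak g)/\operatorname{Ann}M)$.

(iii) The pair is *adapted* to a quotient $A$ of $U(\mathfrak g)$ if the elements $X-\chi(X)$, $X\in\mathfrak s$, generate a proper left ideal of $A$.

**Proposition 2.3.1.** *Let $A$ be a pure quotient of $U(\mathfrak g)$, and let $z_1,\dots,z_c$ ($c\geq 0$) be central elements of $A$. Suppose $(\mathfrak s,\chi)$ is adapted to $A'=A/\sum z_iA$. Then it has a highest weight module $M$ which is an $A'$-module and satisfies*
$$\kappa(A)\ge d(A)-d(M).$$

*Proof.* Let $X\in\mathfrak s$ act on $A$ by $a\mapsto-a(X-\chi(X))$, and let $\mathbb K^c$ act through the $z_i$. Lemma 2.2.1, applied to $\mathfrak s\times\mathbb K^c$, gives a nonzero $A'$-module $N'$ with $\kappa(A)\ge d(A)-d(N')$.

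On $N'$, left multiplication by $X\in\mathfrak s$ equals $\operatorname{ad}X+\chi(X)$. So $N'$ is generated by a finite-dimensional $\mathfrak s$-module whose weights agree with $\chi$ on ${}^u\mathfrak s$. By Lie's theorem, $N'$ has a finite filtration with highest weight factors. One of them has dimension $d(N')$. ∎

**Corollary 2.3.1.** *Suppose that every nonzero quotient of $U(\mathfrak g)$ has an adapted holonomic pair. Then every prime quotient satisfies $\kappa(A)\ge\frac12(d(A)+c(A))$.*

*Proof.* Put $c=c(A)$, and choose a central polynomial subalgebra $C=\mathbb K[z_1,\dots,z_c]$. Filter $A$ by $F_n=C\,U_n(\mathfrak g)$. The graded algebra is a finitely generated commutative $C$-algebra, so it becomes free after inverting some nonzero $t\in C$. After translating the $z_i$, we may assume $t(0)\neq0$. Then $A'=A/\sum z_iA$ is nonzero, and the image of $U_n(\mathfrak g)$ in $A'$ has dimension at most $\rho_n=\operatorname{rank}_CF_n$.

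The image of $U_n(\mathfrak g)$ in $A$ contains $\rho_n$ elements independent over $C$. Multiplying them by the monomials of degree at most $n$ in the $z_i$ gives $n^c\rho_n=O(n^{d(A)})$. Hence $d(A')\le d(A)-c$.

Apply Proposition 2.3.1 to a holonomic pair adapted to $A'$. The resulting module satisfies $2d(M)\le d(A)-c$. ∎

## 3. Reductive Lie algebras

Let $\mathfrak r$ be the Lie algebra of a reductive group, let $U=U(\mathfrak r)$, and let $Z$ be the centre of $U$. The centre of a quotient $A$ is the image of $Z$. We denote its Krull dimension by $c(A)$, whether or not $A$ is prime.

### 3.1. Localization on the flag variety.

Let $\mathcal B$ be the flag variety, $\nu=\dim\mathcal B$, and $\mathfrak t$ the abstract Cartan algebra. Embed $Z$ in $S(\mathfrak t)$ by the Harish-Chandra homomorphism, and put $\widetilde U=U\otimes_ZS(\mathfrak t)$.

Let $\widetilde{\mathcal D}$ be the universal sheaf of twisted differential operators on $\mathcal B$. It is locally isomorphic to $\mathcal D_{\mathcal B}\otimes S(\mathfrak t)$, and it receives a homomorphism from $\widetilde U$. With $\mathfrak t$ in degree one, its graded sheaf consists of the functions on
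$$\widetilde{\mathfrak r}=\{(\mathfrak b,\xi)\in\mathcal B\times\mathfrak r^*:\ \xi([\mathfrak b,\mathfrak b])=0\}.$$
We use two classical results.

- (Beilinson–Bernstein [2].) Every maximal ideal of $Z$ lies under a maximal ideal $\mathfrak m$ of $S(\mathfrak t)$ such that quasi-coherent $\widetilde{\mathcal D}/\mathfrak m\widetilde{\mathcal D}$-modules have no higher cohomology, and $\Gamma(\widetilde{\mathcal D}/\mathfrak m\widetilde{\mathcal D})=\widetilde U/\mathfrak m\widetilde U$.
- (Steinberg [21], with the Jordan decomposition.) If the coadjoint orbit of $\xi$ has dimension $2j$, then the fibre of $p:\widetilde{\mathfrak r}\to\mathfrak r^*$ over $\xi$ has dimension $\nu-j$.

**Lemma 3.1.1.** *For every $U$-module $M$, finitely generated or not, the map $M\to\Gamma(\mathcal B,\widetilde{\mathcal D}\otimes_UM)$ is injective.*

*Proof.* Suppose that $m\ne0$ lies in the kernel. Both functors commute with filtered direct limits, so we may assume $M$ finitely generated. Passing to a quotient, we may assume that every nonzero submodule contains $m$. Then $Um$ is simple, and is killed by a maximal ideal $\mathfrak m_0$ of $Z$.

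For $z\in\mathfrak m_0$ and large $k$, we have $z^kM\cap\ker z^k=0$, and therefore $z^kM=0$. So a power of $\mathfrak m_0$ kills $M$.

Choose $\mathfrak m$ over $\mathfrak m_0$ as above. By faithful flatness, $M$ embeds in $M'=M\otimes_ZS(\mathfrak t)_{\mathfrak m}$. For some $k$, this is a module over $\widetilde U_k=\widetilde U/\mathfrak m^k\widetilde U$. Put $\mathcal D_k=\widetilde{\mathcal D}/\mathfrak m^k\widetilde{\mathcal D}$.

Both $\widetilde U$ and $\widetilde{\mathcal D}$ are flat over $S(\mathfrak t)$. Filtering by powers of $\mathfrak m$ shows that $\Gamma$ is exact on quasi-coherent $\mathcal D_k$-modules and that $\Gamma(\mathcal D_k)=\widetilde U_k$. A free presentation then gives $\Gamma(\mathcal D_k\otimes_{\widetilde U_k}M')=M'$. Thus the injection $M\to M'$ factors through $\Gamma(\widetilde{\mathcal D}\otimes_UM)$, a contradiction. ∎

**Proposition 3.1.1.** *For every nonzero quotient $A=U/I$,*
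$$\kappa(D(\Omega)\otimes A)\le\dim\Omega+\tfrac12(d(A)+c(A)).$$

*Proof.* Put $M=D(\Omega)\otimes A$ and $\mathcal M=\widetilde{\mathcal D}\otimes_UM$. This is a coherent module over $D(\Omega)\otimes\widetilde{\mathcal D}$. A submodule $L\subset M$ generates a submodule $\mathcal L\subset\mathcal M$, with quotient $\widetilde{\mathcal D}\otimes_U(M/L)$. By Lemma 3.1.1, $L$ is the inverse image of $\Gamma(\mathcal L)$ in $M$. Hence $\kappa(M)\le\kappa(\mathcal M)$.

By Bernstein's inequality, the characteristic variety of a nonzero coherent $D(\Omega)\otimes\widetilde{\mathcal D}$-module has dimension at least $\dim\Omega+\nu$. By additivity of multiplicities, a descending chain of submodules of a coherent module has only finitely many factors with characteristic variety of top dimension. Induction on that dimension gives
$$\kappa(\mathcal M)\le\dim\operatorname{Ch}\mathcal M-\dim\Omega-\nu.$$

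Let $\mathcal V\subset\mathfrak r^*$ be the zero set of $\operatorname{gr}I$, and let $\mathcal V_j$ be the union of its orbits of dimension $2j$. Since $\operatorname{Ch}\mathcal M\subset T^*\Omega\times p^{-1}(\mathcal V)$, we obtain
$$\kappa(M)\le\dim\Omega+\max_j(\dim\mathcal V_j-j).$$
We have $\dim\mathcal V_j\le d(A)$. The coadjoint quotient map sends $\mathcal V$ into the zero set of $\operatorname{gr}(I\cap Z)$, which has dimension $c(A)$. Its fibres are finite unions of orbits, so $\dim\mathcal V_j\le2j+c(A)$. Adding the two bounds proves the proposition. ∎

### 3.2. The Krull dimension of the quotients.

Let $\mathfrak b$ be a Borel subalgebra of $\mathfrak r$. By Duflo [7], every primitive ideal of $U$ is the annihilator of a simple highest weight module. By Joseph ([12]; see [11, Kap. 10]), every highest weight module satisfies $d(U/\operatorname{Ann}M)=2d(M)$. So the pairs $(\mathfrak b,\lambda)$ are holonomic, and each nonzero quotient of $U$ has one adapted to it.

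**Theorem 3.2.1.** *Let $A$ be a prime quotient of $U(\mathfrak r)$.*

*(i) We have $\kappa(A)=\frac12(d(A)+c(A))$. In particular, $\kappa(A)=\frac12d(A)$ if $A$ is primitive.*

*(ii) $A$ has finite length if and only if $c(A)=0$.*

*Proof.* Assertion (i) follows from Corollary 2.3.1 and Proposition 3.1.1.

Assertion (ii) is well known. If $c(A)=0$, then $A$ has a central character, and its lattice of ideals embeds in the lattice of submodules of a Verma module [3]. If $c(A)>0$, a maximal ideal of $A$ contains a nonzero central element $t$, and the ideals $t^kA$ decrease strictly. ∎

By 2.1(2), assertion (i) determines $\kappa(U/I)$ for every ideal $I$.

## 4. Algebraic Lie algebras

### 4.1. Statements.

Let $\mathfrak g$ be the Lie algebra of an affine algebraic group $G$.

**Theorem 4.1.1.** *Let $A$ be a prime quotient of $U(\mathfrak g)$.*

*a) We have $\kappa(A)\ge\frac12(d(A)+c(A))$.*

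*b) The following are equivalent:*

*(i) $\kappa(A)=\frac12d(A)$;*

*(ii) $A$ has finite length.*

*In particular, every simple quotient satisfies $\kappa(A)=\frac12d(A)$.*

Stabilizers need not be connected, so in the proof we allow $G$ to be disconnected. Every two-sided ideal is stable under the identity component. We call the $G$-stable ones *$G$-ideals*, and their quotients *$G$-quotients*.

A nonzero $G$-quotient is *$G$-prime* if the product of two nonzero $G$-ideals is nonzero. Equivalently, it is semiprime and its minimal primes are conjugate under $G$. Such a quotient is pure. Each of its nonzero $G$-ideals contains a regular element, so dividing by that ideal lowers $d$.

Finite length can be tested on $G$-ideals. Indeed, consider a factor between consecutive $G$-ideals. The finitely many conjugates of a maximal sub-bimodule intersect in zero, so the factor has finite length as a bimodule.

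**Proposition 4.1.1.** *Let $A$ be a nonzero $G$-quotient of $U(\mathfrak g)$.*

*(i) There is a holonomic pair adapted to $A$.*

*(ii) If $A$ is $G$-prime, one of the following holds.*

*(F) $A$ has finite length, and $\kappa(D(\Omega)\otimes A)\le\dim\Omega+\frac12d(A)$ for every $\Omega$.*

*(I) $A$ does not have finite length, and there is a pair adapted to $A$ whose highest weight $A$-modules all satisfy $2d(M)<d(A)$.*

The theorem follows by taking $G$ connected. Part a) comes from (i) and Corollary 2.3.1. Case (F) then gives equality in b), while case (I) and Proposition 2.3.1 give $\kappa(A)>\frac12d(A)$. The proof of the proposition occupies 4.2 to 4.5.

### 4.2. Reduction along a commutative ideal.

Let $\mathfrak a\subset{}^u\mathfrak g$ be a commutative $G$-stable ideal, and let $x\in\mathfrak a^*$. Let $H$ be the stabilizer of $x$, with Lie algebra $\mathfrak h$, and put $Y=Gx$. Write $\mathfrak m_x$ and $\mathfrak p$ for the ideals of $x$ and $Y$ in $S(\mathfrak a)$. Set
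$$B=U(\mathfrak g)/U(\mathfrak g)\mathfrak p,\qquad U_x=U(\mathfrak h)/U(\mathfrak h)\mathfrak m_x.$$
For a $U_x$-module $M$, the module $\operatorname{Ind}M=U(\mathfrak g)\otimes_{U(\mathfrak h)}M$ is a $B$-module. Note that $\operatorname{Ind}U_x=B/B\mathfrak m_x$.

Choose a smooth irreducible affine locally closed subvariety $V\subset G$ containing $1$, such that $v\mapsto vx$ is finite étale onto a principal open subset $\overline Y_t$ contained in $Y$. To obtain one, take the closure of a closed point of the generic fibre of $G^0\to G^0x$, shrink it, and translate it. Put $C=\mathbb K[V]$.

The next lemma is a version of the algebraic imprimitivity theorem (compare [6, ch. 5], [8] and [17]).

**Lemma 4.2.1.** *(i) The submodules of $\operatorname{Ind}M$ are the $\operatorname{Ind}M'$, for $M'$ a submodule of $M$. Moreover $d(\operatorname{Ind}M)=\dim Y+d(M)$.*

*(ii) For each ideal $I$ of $B$, there is a unique ideal $I_x$ of $U_x$ with $I\operatorname{Ind}U_x=\operatorname{Ind}I_x$. The map $I\mapsto I_x$ preserves products and sends $G$-ideals to $H$-ideals. The ideal $I$ kills $\operatorname{Ind}M$ if and only if $I_x$ kills $M$.*

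*(iii) Put $A=B/I$ and $A_x=U_x/I_x$. Then $C\otimes_{S(\mathfrak a)}A$ is an algebra isomorphic to $D(V)\otimes A_x$, and*
$$d(A)\ge2\dim Y+d(A_x).$$

*Proof.* The action of $\mathfrak g$ on $Y$ lifts to $V$, so we can form the smash product $C\#U(\mathfrak g)$. For $W\in\mathfrak a$, let $w\in C$ be the function $v\mapsto(vx)(W)$. The elements $W-w$ commute with $C$ and form an $\operatorname{ad}\mathfrak g$-stable space. The quotient by the ideal they generate is therefore
$$B_V=C\otimes_{S(\mathfrak a)}B=B\otimes_{S(\mathfrak a)}C.$$

The Lie algebra $C\otimes\mathfrak g$ consists of the $H$-invariant vector fields on the pull-back to $V$ of the principal bundle $G\to Y$. The inclusion $V\subset G$ trivializes this bundle. Hence $C\#U(\mathfrak g)\simeq D(V)\otimes U(\mathfrak h)$, where $1\otimes X$ corresponds to the function $v\mapsto\operatorname{Ad}(v)X$. Since $(vx)(\operatorname{Ad}(v)W)=x(W)$, we obtain
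$$B_V\simeq D(V)\otimes U_x.\tag{1}$$

Let $\mathfrak e\subset C$ be the ideal of the point $1$, and put $\delta=D(V)/D(V)\mathfrak e$. For $X\in\mathfrak h$, moving functions to the right gives $1\otimes X\equiv X-\theta(X)$ modulo $B_V\mathfrak e$, with $\theta(X)\in\mathbb K$. Both $X$ and $1\otimes X$ normalize this left ideal, so $\theta$ is a character of $\mathfrak h$. It vanishes on $\mathfrak a$, and we remove it by composing (1) with an automorphism of $U_x$. Computing $B_V/B_V\mathfrak e$ in two ways now gives an isomorphism of $(B,U_x)$-bimodules $\operatorname{Ind}U_x\simeq\delta\otimes U_x$. Thus
$$\operatorname{Ind}M\simeq\delta\otimes M.\tag{2}$$

(i) The ideal $\mathfrak e$ acts locally nilpotently on this module, and $S(\mathfrak a)$ maps onto every $C/\mathfrak e^k$. So every $B$-submodule is a $B_V$-submodule. As $\delta$ is simple with endomorphism ring $\mathbb K$, these submodules are the $\delta\otimes M'$. The dimension formula follows from the Poincaré–Birkhoff–Witt theorem.

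(ii) Let $b\in B$ come from $U_k(\mathfrak g)$, and let $\Delta\subset C\otimes C$ be the ideal of the diagonal. The map $f\otimes f'\mapsto fbf'$ kills $\Delta^{k+1}$. Since $V\to Y$ is étale, each of $S(\mathfrak a)\otimes C$ and $C\otimes S(\mathfrak a)$ maps onto $(C\otimes C)/\Delta^{k+1}$. It follows that $CI=IC$ in $B_V$.

This is therefore a two-sided ideal, and its formation preserves products. Since $D(V)$ is central simple, it equals $D(V)\otimes I_x$ for a unique ideal $I_x$. The remaining assertions follow from (2).

(iii) Dividing (1) by $CI$ gives the isomorphism. The derivation $\operatorname{ad}t$ is locally nilpotent, so $d(A[t^{-1}])\le d(A)$ by [13, Theorem 4.9], applied modulo $t$-torsion. The algebra $D(V)\otimes A_x$ is a finite module over $A[t^{-1}]$, and its dimension is $2\dim Y+d(A_x)$. ∎

### 4.3. The support of a quotient.

For a quotient $A$ of $U(\mathfrak g)$, put
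$$\Sigma(A)=\{y\in\mathfrak a^*:\ A\mathfrak m_y\ne A\}.$$
This set is nonempty if $A\neq0$. To see this, we may assume $A$ prime. The image $C_0$ of $S(\mathfrak a)$ is then a domain [6, 3.3.4]. With $C_0$ acting on the right, $A$ is a finitely generated $U(\mathfrak g)\otimes C_0$-module containing $C_0$. By generic freeness [6, 2.6.3], it is free and nonzero over a principal localization of $C_0$, so it has a nonzero fibre.

**Lemma 4.3.1.** *Let $A$ be a $G$-quotient of $B$ with $\Sigma(A)\subset Y$.*

*(i) The map $I\mapsto I_x$ is a bijection from the $G$-ideals of $A$ onto the $H$-ideals of $A_x$.*

*(ii) For every $\Omega$, we have $\kappa(D(\Omega)\otimes A)\le\kappa(D(\Omega\times V)\otimes A_x)$.*

*Proof.* Let $\mathfrak q\subset S(\mathfrak a)$ be the ideal of $\overline Y\setminus Y$. The quotient $A/A\mathfrak q$ has empty support, so $A\mathfrak q^k=\mathfrak q^kA=A$ for all $k$. Hence a nonzero left or right $A$-module, regarded as a quasi-coherent sheaf on $\overline Y$, has nonzero restriction to $Y$.

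(i) Regard $A$ as a $G$-equivariant sheaf through right multiplication. Its fibre at $x$ is $\operatorname{Ind}A_x$. Taking the fibre is an equivalence between equivariant quasi-coherent sheaves on $Y=G/H$ and rational $H$-modules. Together with the preceding paragraph, this gives injectivity.

Let $J$ be an $H$-ideal of $A_x$. Then $\operatorname{Ind}J$ defines an equivariant subsheaf of $A|_Y$. The elements of $A$ which restrict to sections of it form the set
$$I=\{a\in A:\ \operatorname{Ad}(g)a\text{ maps into }\operatorname{Ind}J\text{ for all }g\in G\}.$$
This is a $G$-stable left ideal, hence a $G$-ideal. Since $Y$ is open in the affine variety $\overline Y$, the restriction of $I$ to $Y$ is the given subsheaf. Thus $I_x=J$.

(ii) The images of finitely many translates $g_iV$ cover $Y$. The functors $\mathbb K[g_iV]\otimes_{\mathbb K[\overline Y]}-$ are exact, and no nonzero $A$-module is killed by all of them. Since $G$ acts on $A$, all the algebras $\mathbb K[g_iV]\otimes_{\mathbb K[\overline Y]}A$ are isomorphic to $D(V)\otimes A_x$. Apply these functors to the left ideals of $D(\Omega)\otimes A$, and use 2.1(4). ∎

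**Lemma 4.3.2.** *Let $A$ be a $G$-prime quotient of $U(\mathfrak g)$ with $0\ne A\mathfrak p\ne A$. Then $A$ does not have finite length.*

*Proof.* Otherwise $N=A\mathfrak p^k$ satisfies $N\mathfrak p=N$ for some $k$. Let $s_1,\dots,s_m$ generate $\mathfrak p^k$. Since $\mathfrak p^kA$ contains a regular element, the map $a\mapsto(as_i)_i$ embeds $A$ in $N^{\oplus m}$.

This is an embedding of finitely generated modules over the noetherian ring $U(\mathfrak g)\otimes S(\mathfrak a)$, whose second factor is central. For large $j$, the Artin–Rees lemma gives $A=A\cap N^{\oplus m}\mathfrak p^j\subset A\mathfrak p$, a contradiction. ∎

### 4.4. The terminal case.

We call $(G,A)$ *terminal* in either of two situations:

- ${}^u\mathfrak g=0$;
- ${}^u\mathfrak g$ is a Heisenberg algebra of dimension $2n+1$, $n\ge0$, whose centre is spanned by a $G$-fixed element $z$ equal to $1$ in $A$.

We prove Proposition 4.1.1 in the second situation. For the first, take $n=0$ and omit $z$.

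Let $R$ be a Levi subgroup of $G$, with Lie algebra $\mathfrak r$. Write ${}^u\mathfrak g=E\oplus\mathbb Kz$ with $E$ stable under $R$. The action on the symplectic space $E$ gives a homomorphism $q:\mathfrak r\to\mathfrak{sp}(E)\subset\mathcal W_n$. The formula $X\mapsto X\otimes1+1\otimes q(X)$ extends to an $R$-equivariant isomorphism
$$U(\mathfrak g)/(z-1)\simeq U(\mathfrak r)\otimes\mathcal W_n.$$
As $\mathcal W_n$ is central simple, $A=A'\otimes\mathcal W_n$ for an $R$-quotient $A'$ of $U(\mathfrak r)$ with the same lattice of ideals. We have $d(A)=d(A')+2n$.

Choose a Borel subalgebra $\mathfrak b\subset\mathfrak r$ and a $\mathfrak b$-stable Lagrangian subspace $L\subset E$. Put $\mathfrak s=\mathfrak b\oplus L\oplus\mathbb Kz$ and $F=\mathcal W_n/\mathcal W_nL$. The algebra $q(\mathfrak b)$ acts on the generator of $F$ by a character. So the modules induced from the characters of $\mathfrak s$ with $\chi(L)=0$ and $\chi(z)=1$ are exactly the tensor products of a Verma module with $F$. Their quotients are the $M\otimes F$, with $M$ a highest weight $\mathfrak r$-module.

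Such a quotient has dimension $d(M)+n$ and annihilator $\operatorname{Ann}M\otimes\mathcal W_n$. By 3.2, these pairs are holonomic and one of them is adapted to $A$. This proves (i).

Suppose $A$ is $G$-prime, so that $A'$ is semiprime with conjugate minimal primes. If $c(A')=0$, then (F) follows from Theorem 3.2.1(ii) and Proposition 3.1.1, applied to $\Omega\times\mathbb K^n$.

If $c(A')>0$, then $A$ does not have finite length. A highest weight $A'$-module $M$ has a central character, so its annihilator lies in no minimal prime of $A'$. That annihilator contains a regular element, whence $2d(M)<d(A')$. This is (I).

### 4.5. End of the proof.

We use induction on $\dim G$, and may assume $\mathfrak u={}^u\mathfrak g\ne0$. Let $\mathfrak u_2$ be the inverse image in $\mathfrak u$ of the centre of $\mathfrak u/\mathfrak z(\mathfrak u)$. Take for $\mathfrak a$ the centre of $\mathfrak u_2$; it contains $\mathfrak z(\mathfrak u)$. For $x\in\mathfrak a^*$, put
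$$G_1=H/\exp(\ker x),\qquad\mathfrak g_1=\mathfrak h/\ker x.$$
If $x=0$, then $U_x=U(\mathfrak g_1)$. Otherwise $U_x=U(\mathfrak g_1)/(z-1)$, where $z\in\mathfrak a/\ker x$ is defined by $x(z)=1$.

*Proposition 4.1.1 holds for the nonzero $G_1$-quotients of $U_x$.* If $\dim G_1<\dim G$, this is the induction hypothesis. Otherwise $\mathfrak h=\mathfrak g$ and $\mathfrak a=\mathbb Kz$. Then $\mathfrak u_2$ is a Heisenberg algebra. Since $[\mathfrak u,\mathfrak u_2]\subset\mathbb Kz$, the algebra $\mathfrak u$ acts on it by inner derivations. Thus $\mathfrak u=\mathfrak u_2+\mathfrak c$, where $\mathfrak c$ is the centralizer of $\mathfrak u_2$. The ideal $\mathfrak c/\mathbb Kz$ meets the centre of $\mathfrak u/\mathbb Kz$ trivially, so it is zero. Hence $\mathfrak u=\mathfrak u_2$, and we are in the terminal case.

*Pairs lift from $\mathfrak g_1$ to $\mathfrak g$.* Let $A$ be a quotient of $B$, and take a pair adapted to $A_x$. If $x\neq0$, we may assume that its subalgebra contains $z$ and that its character takes the value $1$ on $z$. Indeed, adjoining $z$ keeps the pair adapted and creates no new highest weight modules.

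Let $(\mathfrak s,\chi)$ be the inverse image of this pair in $\mathfrak h$, viewed as a pair for $\mathfrak g$. By Lemma 4.2.1(i) and (ii), it is adapted to $A$, and its highest weight modules are the $\operatorname{Ind}M$, with $M$ a highest weight module of the original pair. Parts (ii) and (iii) of the same lemma give
$$d(U(\mathfrak g)/\operatorname{Ann}\operatorname{Ind}M)\ge2\dim Y+d(U_x/\operatorname{Ann}M).$$
So the lift of a holonomic pair is holonomic.

*Proof of (i).* Choose $x\in\Sigma(A)$, and put $\overline A=A/A\mathfrak p$. Since $\operatorname{Ind}\overline A_x=A/A\mathfrak m_x\ne0$, the algebra $\overline A_x$ is nonzero. Lift a holonomic pair adapted to it.

*Proof of (ii).* Assume that $A$ is $G$-prime. There are two cases.

Suppose first that $A\mathfrak p\ne0$ for some $x\in\Sigma(A)$. By Lemma 4.3.2, $A$ does not have finite length. The highest weight modules of the pair just constructed from $x$ are killed by $\mathfrak p$. Those which are $A$-modules therefore satisfy
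$$2d(M)\le d(A/A\mathfrak p)<d(A).$$
This is (I).

Suppose next that $A\mathfrak p=0$ for every $x\in\Sigma(A)$. Then the closure of each orbit in $\Sigma(A)$ contains $\Sigma(A)$. So $\Sigma(A)$ is a single orbit $Y$, and $A$ is a quotient of $B$. By Lemmas 4.2.1(ii) and 4.3.1(i), $A_x$ is $G_1$-prime, and it has finite length if and only if $A$ does.

If $A_x$ satisfies (F), Lemmas 4.3.1(ii) and 4.2.1(iii) give
$$\kappa(D(\Omega)\otimes A)\le\dim\Omega+\dim Y+\tfrac12d(A_x)\le\dim\Omega+\tfrac12d(A).$$
If $A_x$ satisfies (I), lift the pair which (I) provides. Its highest weight $A$-modules are induced from highest weight $A_x$-modules $M$, and
$$2d(\operatorname{Ind}M)=2\dim Y+2d(M)<2\dim Y+d(A_x)\le d(A).$$
This completes the proof of Proposition 4.1.1 and of Theorem 4.1.1. ∎

### 4.6. Examples.

**4.6.1.** Let $\mathfrak g$ be unimodular and quasi-reductive in the sense of [9], with centre $\mathfrak z$ and reductive factor $\mathfrak r$. Let $\mu$ be the restriction to ${}^u\mathfrak z$ of a form of reductive type. By the structure theorem of [9] for such algebras, the forms on ${}^u\mathfrak g$ extending $\mu$ make up a single orbit of the unipotent radical.

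Dividing $U({}^u\mathfrak g)$ by the elements $X-\mu(X)$, $X\in{}^u\mathfrak z$, therefore gives a Weyl algebra $\mathcal W_n$. Its derivations are inner, so the corresponding quotient of $U(\mathfrak g)$ is $U(\mathfrak r)\otimes\mathcal W_n$. All primitive quotients of this algebra have finite length, and satisfy $\kappa=d/2$.

**4.6.2.** The algebra $\mathfrak g=\mathfrak{gl}_n\ltimes\mathbb K^n$ is quasi-reductive but not unimodular. It has an open coadjoint orbit, so $U(\mathfrak g)$ is primitive (see [18]). Here $d=n(n+1)$, and Theorem 5.1.1 gives $\kappa=d/2+n$. Thus $\kappa-d/2$ can be arbitrarily large for primitive quotients.

## 5. Arbitrary Lie algebras

We no longer assume that $\mathfrak g$ is algebraic.

### 5.1. The enveloping algebra.

Write $\mathfrak g=\mathfrak l\oplus\mathfrak v$, with $\mathfrak l$ semisimple and $\mathfrak v$ the solvable radical. A maximal solvable subalgebra $\mathfrak b$ is the sum of $\mathfrak v$ and a Borel subalgebra of $\mathfrak l$.

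**Theorem 5.1.1.** *We have*
$$\kappa(U(\mathfrak g))=\dim\mathfrak b=\dim\mathfrak v+\tfrac12(\dim\mathfrak l+\operatorname{rank}\mathfrak l).$$

*Proof.* The lower bound is classical: $U(\mathfrak g)$ is free over $U(\mathfrak b)$, and $\kappa(U(\mathfrak b))=\dim\mathfrak b$ (see [19], [16]).

Filter $U(\mathfrak g)$ by placing $\mathfrak l$ in degree $0$ and $\mathfrak v$ in degree $1$. The graded algebra is $S(\mathfrak v)\#U(\mathfrak l)$, and passage to graded left ideals preserves strict inclusions.

Embed $S(\mathfrak v)$ in $D(\mathfrak v^*)$. Then $D(\mathfrak v^*)\#U(\mathfrak l)$ is a free right module over $S(\mathfrak v)\#U(\mathfrak l)$, with basis the monomials in the partial derivatives. So extension of left ideals also preserves strict inclusions.

Finally, $X\in\mathfrak l$ acts on $D(\mathfrak v^*)$ by commutation with a linear vector field $\tau(X)$. The elements $X-\tau(X)$ commute with $D(\mathfrak v^*)$ and give an isomorphism
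$$D(\mathfrak v^*)\#U(\mathfrak l)\simeq D(\mathfrak v^*)\otimes U(\mathfrak l).$$
Proposition 3.1.1, with $\Omega=\mathfrak v^*$ and $A=U(\mathfrak l)$, gives the upper bound. ∎

**Remark 5.1.1.** The formula holds over every field of characteristic zero, with the rank computed over an algebraic closure. The upper bound descends by faithful flatness. For the lower bound, $\mathfrak b$ is defined over a finite extension, and a finite extension of scalars does not change the Krull dimension.

### 5.2. Example.

Theorem 4.1.1 b) fails without algebraicity. Choose $\alpha\in\mathbb K\setminus\mathbb Q$, and let $A$ be the Ore extension of $\mathbb K[y_1^{\pm1},y_2^{\pm1}]$ by an element $X$ with
$$[X,y_1]=y_1,\qquad[X,y_2]=\alpha y_2.$$
It is a quotient of the enveloping algebra of the solvable Lie algebra spanned by $X$, $y_1^{\pm1}$ and $y_2^{\pm1}$.

Distinct Laurent monomials have distinct eigenvalues under $\operatorname{ad}X$. So the coefficient ring has no nonzero proper stable ideal, and $A$ is simple. But $d(A)=3$, so $\kappa(A)\ne\frac12d(A)$.
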